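\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\avg}{\mathbb{E}_q\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title{Delocalisation of holomorphic Hecke cusp forms in the weight aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

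\begin{abstract}
Let $f$ be a holomorphic Hecke cusp form of weight $k$ for $\SL_2(\Z)$, scaled so that $F=y^{k/2}|f|$ has $L^2$-norm one. We prove the essentially optimal bound $\norm{F}_1\gg_\eps k^{-\eps}$. More precisely, a set of measure $k^{-\eta}$ carries mass $O_\eta(k^{-c\eta^2})$, and $\norm{F}_r\ll_r k^{C(r-2)^2}$ for $r>2$, where $c,C>0$ are absolute constants.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about an eigenfunction of high frequency is whether its mass can accumulate on a small set. For Hecke eigenforms this is not expected to happen, even if the set is allowed to vary with the form and to be rough at the scale of a wavelength. The expectation is usually expressed by asking that the $L^r$-norms have the same size as the $L^2$-norm, up to an arbitrarily small power of the frequency. For Hecke--Maa{\ss} forms on the modular surface this holds for $0<r\le4$, by a theorem of Ki \cite{Ki}.

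For holomorphic forms of large weight, no such statement seems to have been known for any $r\neq2$. In this paper we prove it for all $r<2$. Let $\mu$ be the hyperbolic probability measure on $X=\SL_2(\Z)\backslash\HH$. Let $f$ be a holomorphic Hecke cusp form of weight $k$ for $\SL_2(\Z)$, and scale it so that the function $F(z):=y^{k/2}|f(z)|$ on $X$ satisfies $\norm{F}_2=1$.

\begin{theorem}\label{thm:lower}
For $0<r\le2$ and $\eps>0$, we have $k^{-\eps}\ll_{r,\eps}\norm{F}_r\le1$.
\end{theorem}

We deduce this from an upper bound whose exponent vanishes to second order at $r=2$.

\begin{theorem}\label{thm:upper}
There is an absolute constant $C\ge1$ such that $\norm{F}_r\ll_r k^{C(r-2)^2}$ for $2<r<\infty$.
\end{theorem}

By H\"older's inequality, $\int_EF^2\,d\mu\le\norm{F}_r^2\,\mu(E)^{1-2/r}$. The choice $r=2+\eta/(12C)$ gives the following statement, with $c=1/(72C)$.

\begin{corollary}\label{cor:sets}
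Let $0<\eta\le1$. Every measurable set $E\subset X$ with $\mu(E)\le k^{-\eta}$ satisfies
\[
\int_EF^2\,d\mu\ll_\eta k^{-c\eta^2}.
\]
\end{corollary}

The set $\{F>k^{\eps}\}$ has measure at most $k^{-2\eps}$, so for large $k$ it carries at most half of the mass. Hence $\frac12\le k^{(2-r)\eps}\norm{F}_r^r$ for $r\le2$, and Theorem \ref{thm:lower} follows. Theorem \ref{thm:upper} and Jensen's inequality also give the entropy bound $0\le\int_XF^2\log F\,d\mu=o(\log k)$.

\medskip

Holowinsky and Soundararajan \cite{HS} proved that the measures $F^2\,d\mu$ converge to $\mu$, and this was extended to logarithmically small scales in \cite{LMR}. These results do not apply to rough sets, for which one has relied on the fourth moment. Blomer, Khan and Young \cite{BKY} conjectured that $y^{k/2}f$ has Gaussian moments and proved that $\norm{F}_4^4\ll k^{1/3+\eps}$. Their bound gives
\[
\norm{F}_1\gg k^{-\frac16-\eps},\qquad \norm{F}_r\ll k^{\frac{r-2}{6r}+\eps}\quad(2\le r\le4),
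\]
and it excludes concentration on sets of measure $k^{-\eta}$ when $\eta>1/3$. The fourth moment is bounded on average over $f$ and $k$ \cite{Khan}, and individually under the generalised Riemann hypothesis \cite{Zenz}. Any bound $\norm{F}_4\ll k^{\delta}$ with fixed $\delta>0$ would still lose a power of $k$ in Theorem \ref{thm:lower}.

Ki's proof opens the Fourier expansion and uses the oscillation of the Bessel function in the vertical direction. The Whittaker function of a holomorphic form does not oscillate, so this method cannot be applied to $f$. We apply it instead to the Maa{\ss} forms and Eisenstein series in the spectral expansion of a truncation of $F$. As in \cite{RS,IS,BL}, we start from the fact that Hecke relations propagate large values. In our setting this is the pointwise inequality $F\le T_{p^2}F+2T_pF$, which we average over primes $p$. There are then two obstacles.

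\begin{enumerate}[(i)]
\item The primes have to be very small compared to $k$, and no cancellation is known in such short sums of Hecke eigenvalues. Following Linnik and Duke--Kowalski \cite{DK}, we use the large sieve to show that cancellation fails for very few forms. A variant of Ki's argument shows that none of them correlates with a function of small support.

\item The average of $T_{p^2}$ is not small on the continuous spectrum, where it is typically close to $1$. We cannot discard $T_{p^2}$, since the eigenvalues of $f$ at all small primes might be close to zero. We must therefore exclude the possibility that a truncation of $F$ is largely made up of Eisenstein series. This is the main step, and it is done by a second moment argument on coverings of level $q^2$.
\end{enumerate}

\begin{remark}
The Hecke hypothesis is necessary. The peak forms studied by Han and Huang \cite{HH} have a positive proportion of their mass on a set of measure $O(1/k)$.
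\end{remark}

\begin{remark}
One can take $C=10^9$, and we have not tried to reduce this value. Theorem \ref{thm:upper} improves on \cite{BKY} only for $r$ close to $2$. We do not obtain $\norm{F}_r\ll k^\eps$ for any fixed $r>2$. The loss comes from the exceptional forms in (i).
\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:forms} collects the facts about automorphic forms that we need. In Section \ref{sec:pairs} we describe the coverings of level $q^2$ and construct cuspidal functions on them. Section \ref{sec:osc} shows that a single Maa{\ss} form or Eisenstein series has little mass on a small set. In Section \ref{sec:sieve} we combine this with the large sieve to describe how averaged Hecke operators act on functions of small support. In Section \ref{sec:dyadic} we reduce Theorem \ref{thm:upper} to a comparison between level sets of $F$, which is proved in Sections \ref{sec:strategy} and \ref{sec:proof}.

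\subsection{Asymptotic notation}
We fix an integer $m\ge2\cdot10^5$ and assume that $k$ is large in terms of $m$. Implied constants may depend on $m$. We write $A\prec B$ if $A\ll_\eps k^\eps B$ for every $\eps>0$. We put
\[
\ell:=\log k,\qquad R:=k^{6400/m},\qquad L:=\ell^m,\qquad Q:=L^{10}.
\]
Thus $R$ is a small power of $k$, while $L,Q\prec1$. Let $\cP$ be the set of primes in $(L,2L]$, and let $\cQ$ be the set of primes $q\equiv3\pmod4$ in $(Q,2Q]$. The letter $q$ always denotes an element of $\cQ$, and $\mathbb{E}_q$ is the average over $\cQ$. Norms and inner products on quotients of $\HH$ refer to the hyperbolic probability measure, always denoted $\mu$, and $\norm{\cdot}$ is the $L^2$-norm. The support of a function means the set where it is non-zero.

\section{Automorphic forms}\label{sec:forms}

\subsection{Hecke operators}
We use the normalisation
\[
T_nu(z):=\frac1{\sqrt n}\sum_{ad=n}\ \sum_{0\le b<d}u\Big(\frac{az+b}{d}\Big).
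\]
For $(n,N)=1$ this operator is self-adjoint on $L^2(\Gamma_0(N)\backslash\HH)$, and its norm is the constant $T_n1$. It preserves non-negativity and commutes with $u(z)\mapsto u(dz)$ for $d\mid N$. For a prime $p\nmid N$ we have $T_p^2=T_{p^2}+1$.

The \emph{$p$-neighbours} of $z\in X$ are the points $z_0,\dots,z_p$ of $X$ represented by $pz$ and $(z+b)/p$ for $0\le b<p$. Thus $\sum_iu(z_i)=\sqrt p\,T_pu(z)$. We set $\hgt(z):=\max_{\gamma\in\SL_2(\Z)}\operatorname{Im}\gamma z$, so that $\log\hgt$ is $1$-Lipschitz for the hyperbolic metric. Applying $T_n$ increases each of the following by a factor at most $n^{O(1)}$: the supremum of a function, its Lipschitz constant, the measure of its support, and the maximal height on its support.

\subsection{The holomorphic form}
The function $\tilde F:=y^{k/2}f$ satisfies $T_n\tilde F=\lambda(n)\tilde F$, where $|\lambda(p)|\le2$ by Deligne's theorem. Taking absolute values in $\tilde F=\lambda(p)T_p\tilde F-T_{p^2}\tilde F$ gives
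\begin{equation}\label{eq:sub}
F\le T_{p^2}F+2T_pF.
\end{equation}
Isolating one term in the relation $T_p\tilde F=\lambda(p)\tilde F$ gives
\begin{equation}\label{eq:partner}
F(z_i)\le\sum_{j\ne i}F(z_j)+2\sqrt p\,F(z)\qquad(0\le i\le p).
\end{equation}

By \cite{Xia}, we have $\norm{F}_\infty\prec k^{1/4}$. Cauchy's estimate for $f'$ on the disc of radius $y/k$ about $z$ shows that $F$ has Lipschitz constant $O(k\norm{F}_\infty)$. Hence $F\le k^{1/2}$, and $F$ is $k^2$-Lipschitz. Finally, Parseval's identity, Deligne's bound and the estimate $L(1,\sym^2f)^{-1}\prec1$ from \cite{HL} give, for $y_0\ge1$,
\begin{equation}\label{eq:cusp}
\int_{\hgt>y_0}F^2\,d\mu\prec\frac1{\Gamma(k)}\int_0^\infty v^{k-2}e^{-v}\sum_{n\le v/(4\pi y_0)}\lambda(n)^2\,dv\prec\frac1{y_0}.
\end{equation}

\subsection{The spectrum in weight zero}
Let $N\in\{1,q^2\}$. The space $L^2(\Gamma_0(N)\backslash\HH)$ is the orthogonal sum of the constants, the cuspidal subspace and the continuous spectrum \cite[Chapter 7]{Iw}. We write $P$ for the orthogonal projection onto the continuous spectrum.

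The cuspidal subspace has an orthonormal basis of the following shape \cite[Section 5]{BM}. Each $L^2$-normalised Maa{\ss} newform $\varphi^*$ of level $N'\mid N$ contributes at most three basis vectors. They are combinations of the functions $\varphi^*(dz)$, $d\mid N/N'$, with coefficients of size $N^{O(1)}$.

The continuous spectrum is furnished by the Eisenstein series $E_{\mathfrak a}(z,\frac12+it)$ attached to the cusps. By \cite[Theorem 6.1]{Young}, each of them is a combination, with coefficients of size $N^{O(1)}$, of the series $E_{\chi,\chi}(dz,\frac12+it)$. Here $\chi$ is primitive and $d\operatorname{cond}(\chi)^2\mid N$. For $p\nmid N$, the eigenvalues of $T_p$ and $T_{p^2}$ on the latter series are
\begin{equation}\label{eq:eis}
2\operatorname{Re}\big(\chi(p)p^{-it}\big)\qquad\text{and}\qquad1+2\operatorname{Re}\big(\chi(p)^2p^{-2it}\big).
\end{equation}

Let $\varphi$ be one of the cuspidal basis vectors or one of the series $E_{\mathfrak a}(z,\frac12+it)$, and suppose that its spectral parameter satisfies $|t|\le k^{20}$. With $W_t(v):=\sqrt v\,e^{\pi|t|/2}K_{it}(v)$, we have
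\begin{equation}\label{eq:fourier}
\varphi(z)=\varphi_0(y)+\sum_{n\ne0}\frac{a(n)}{\sqrt{|n|}}W_t(2\pi|n|y)e^{2\pi inx},
\end{equation}
where $\varphi_0(y)\prec\sqrt y$ and
\begin{equation}\label{eq:fourth}
\sum_{0<|n|\le Z}|a(n)|^4\ll_\eps Z(kZ)^\eps\qquad(Z\ge1).
\end{equation}
Since $N\prec1$, it is enough to check this for $\varphi^*$ and $E_{\chi,\chi}$. For $E_{\chi,\chi}$ it follows from the Fourier expansion in \cite[Proposition 4.1]{Young} and the classical bound $L(1+2it,\chi^2)^{-1}\prec1$. For $\varphi^*$ we have $|a(n)|\prec|\lambda_{\varphi^*}(|n|)|$ by \cite{HL}. By the bound $|\lambda_{\varphi^*}(p^j)|\le(j+1)p^{7j/64}$ of Kim and Sarnak \cite[Appendix 2]{Kim}, a comparison of Euler products at $s=1+\eps$ gives
\[
\sum_n\frac{\lambda_{\varphi^*}(n)^4}{n^s}\ll_\eps\zeta(s)L(s,\sym^2\varphi^*)^2L(s,\sym^2\varphi^*\times\sym^2\varphi^*).
\]
The right-hand side is $\prec1$ by \cite[Theorem 2]{Li}. Compare \cite[Lemma 3.6]{GRS}.

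\section{Pairs of neighbours}\label{sec:pairs}

Let $\Gamma_q\subset\SL_2(\Z)$ be the group of matrices that are diagonal modulo $q$, and let $Y_q:=\Gamma_q\backslash\HH$. The map $z\mapsto z/q$ identifies $Y_q$ with $\Gamma_0(q^2)\backslash\HH$, and we use it to transport the Hecke operators to $Y_q$. A function $u$ on $X$ gives three functions on $Y_q$, namely $u$ itself and
\[
u^+(z):=u(qz),\qquad u^-(z):=u(z/q).
\]
These three pullbacks are isometries and commute with $T_n$ for $q\nmid n$. In the other direction, for $u$ on $Y_q$ we put
\[
\Tr u(z):=\sum_{\gamma\in\Gamma_q\backslash\SL_2(\Z)}u(\gamma z),\qquad\text{so that}\qquad\int_{Y_q}u\,d\mu=\frac1{q(q+1)}\int_X\Tr u\,d\mu.
\]

The $q$-neighbours of $z$ are indexed by $\mathbb P^1(\mathbb F_q)$ in such a way that $q\gamma z$ corresponds to the bottom row of $\gamma$, and $(\gamma z)/q$ to the top row. As $\gamma$ runs through $\Gamma_q\backslash\SL_2(\Z)$, the pair $(q\gamma z,(\gamma z)/q)$ therefore runs through the pairs $(z_i,z_j)$ with $i\ne j$.

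For real functions $u,v$ on $X$ and a weight $\omega:Y_q\to[0,1]$, we define
\[
\cE_q(u,v;\omega):=(q+1)\int_{Y_q}u^+v^-\omega\,d\mu.
\]
If $\omega$ is the pullback of a function $\beta$ on $X$, then
\begin{equation}\label{eq:Ebeta}
\cE_q(u,v;\beta)=\frac1q\int_X\beta(z)\sum_{i\ne j}u(z_i)v(z_j)\,d\mu(z).
\end{equation}
In particular, for $u,v\ge0$ and any weight $\omega$,
\begin{equation}\label{eq:ET}
\cE_q(u,v;\omega)\le\cE_q(u,v;1)=\langle T_qu,T_qv\rangle-\tfrac{q+1}q\langle u,v\rangle\le\langle T_{q^2}u,v\rangle.
\end{equation}

The next lemma bounds a non-negative function on $Y_q$ by a cuspidal function and a small multiple of its trace. Cuspidal means that the constant terms at all cusps vanish.

\begin{lemma}\label{lem:cuspidal}
For a compactly supported continuous function $u\ge0$ on $Y_q$, let
\[
\Pi u(z):=u(z)-\frac1q\sum_{\tr g=2}u(gz)+\frac1q\sum_{\tr g=0}u(gz),
\]
where $g$ runs over $\SL_2(\mathbb F_q)$. Then $\Pi u$ is a cuspidal function on $Y_q$ with $\norm{\Pi u}\ll q\norm{u}$, and
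\[
u\le\Pi u+\frac2q\Tr u.
\]
\end{lemma}

\begin{proof}
We have $\Pi u(z)=q^{-1}\sum_g\kappa(g)u(gz)$, where
\[
\kappa(g):=q\mathbf 1_{g=I}-\mathbf 1_{\tr g=2}+\mathbf 1_{\tr g=0}.
\]
Since $\kappa$ is a class function, $\Pi u$ is $\Gamma_q$-invariant. Each trace is attained $O(q^2)$ times, which gives the bound on the norm.

Write $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ and $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. We claim that $\sum_{x\in\mathbb F_q}\kappa(gn(x))=0$. If $c\ne0$, the trace $a+d+cx$ takes each value once, and the claim follows. If $c=0$, the trace is $a+a^{-1}$. This is non-zero because $q\equiv3\pmod4$. It equals $2$ only for $a=1$, and then the sum is $q-q$. It follows that, for $\sigma\in\SL_2(\Z)$,
\[
\sum_{x\bmod q}\Pi u(\sigma n(x)z)=\frac1q\sum_hu(hz)\sum_{x\bmod q}\kappa(\sigma^{-1}hn(-x))=0.
\]
Hence the constant term of $\Pi u$ at $\sigma\infty$ vanishes.

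Finally, the equation $sa+s^{-1}d=2$ has at most two solutions $s\in\mathbb F_q^\times$. Each coset of the diagonal subgroup therefore contains at most two elements of trace $2$, so $\sum_{\tr g=2}u(gz)\le2\Tr u(z)$. This gives the last assertion.
\end{proof}

\section{Oscillatory integrals}\label{sec:osc}

We need a weak form of Ki's theorem that also covers level $q^2$ and Eisenstein series. The proof follows his method \cite{Ki}. It is short because we can discard the transition range of the Bessel function in $L^2$.

Put $T:=2+|t|$. We use the following standard estimates, see \cite{Balogh} and \cite[Lemma 3.1]{GRS}. For all spectral parameters $t$, we have $W_t(v)\ll T$ for $v>0$, and $W_t(v)\ll e^{-v/5}$ for $v\ge2|t|$. For $t\ge1$ and $0<\xi<1$,
\begin{equation}\label{eq:bessel}
W_t(t\xi)=\frac{\sqrt{2\pi\xi}}{(1-\xi^2)^{1/4}}\Big(\sin\big(\tfrac\pi4+tH(\xi)\big)+O\big(\min\{1,t^{-1}(1-\xi)^{-3/2}\}\big)\Big),
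\end{equation}
where $H(\xi):=\operatorname{arccosh}(1/\xi)-\sqrt{1-\xi^2}$. For $t\ge1$ and $1<\xi\le2$, we have
\[
W_t(t\xi)\ll(\xi-1)^{-1/4}\exp\big(-c_0t(\xi-1)^{3/2}\big)
\]
with an absolute constant $c_0>0$.

\begin{lemma}\label{lem:single}
Let $\varphi$ be as in \eqref{eq:fourier}. If $E\subset[0,1]\times[R^{-1},R]$ has hyperbolic area at most $R^{-29}$, then
\[
\int_E|\varphi|^2\,\frac{dx\,dy}{y^2}\prec R^{-1}.
\]
\end{lemma}

\begin{proof}
In this proof we integrate over $[0,1]\times[R^{-1},R]$ with respect to $dx\,dy/y$. The set $E$ then has measure at most $R^{-28}$, and it suffices to show that $\int_E|\varphi|^2\prec R^{-2}$. The constant term is acceptable, and the terms with $|n|>R^2T$ are exponentially small, so we discard both. By \eqref{eq:fourth}, what remains is $\prec RT^{3/2}$ pointwise. This suffices if $|t|\le R^8$. As $W_t$ is even in $t$, we may now assume that $t>R^8$.

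Let $\Delta:=R^{-4}$. Let $b(\xi):=\sqrt{2\pi\xi}\,(1-\xi^2)^{-1/4}$ for $\xi\in[\Delta,1-\Delta]$, and $b(\xi):=0$ otherwise. Since $t>\Delta^{-2}$, the estimates above give
\[
\int_0^\infty\Big|W_t(t\xi)-b(\xi)\sin\big(\tfrac\pi4+tH(\xi)\big)\Big|^2\,\frac{d\xi}\xi\ll\Delta^{1/2}=R^{-2}.
\]
By Parseval's identity and \eqref{eq:fourth}, replacing $W_t$ by this approximation changes $\varphi$ by a function whose square integral is $\prec R^{-2}$. We separate the two signs of $n$ and the two exponentials in the sine. The four resulting sums are treated alike, so we consider only
\[
\varphi_1(z):=\sum_{n>0}\frac{a(n)}{\sqrt n}\,b\Big(\frac{2\pi ny}t\Big)e^{itH(2\pi ny/t)}e^{2\pi inx}.
\]
Here only $t/(2\pi R^5)\le n\le Rt$ contribute. By the Cauchy--Schwarz inequality, it is enough to prove that $\int|\varphi_1|^4\prec R^{11}$.

Integrating over $x$ gives
\[
\int|\varphi_1|^4\le\sum_{n_1+n_2=n_3+n_4}\ \prod_{j=1}^4\frac{|a(n_j)|}{\sqrt{n_j}}\ \Big|\int_{1/R}^R\prod_{j=1}^4b(\xi_j)\,e^{it\Phi(y)}\,\frac{dy}y\Big|,
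\]
where $\xi_j:=2\pi n_jy/t$ and $\Phi:=H(\xi_1)+H(\xi_2)-H(\xi_3)-H(\xi_4)$. The amplitude is supported on an interval, on which it is increasing and $O(R^4)$. The terms with $n_1\in\{n_3,n_4\}$ therefore contribute $\prec R^4$.

For the other terms we use $\xi H'(\xi)=-\sqrt{1-\xi^2}$. Since $\xi_1+\xi_2=\xi_3+\xi_4$, the function $y\Phi'(y)$ is a second difference:
\[
y\Phi'(y)=(\xi_3-\xi_1)(\xi_4-\xi_1)\int_0^1\!\!\int_0^1\frac{ds\,ds'}{\big(1-(\xi_1+s(\xi_3-\xi_1)+s'(\xi_4-\xi_1))^2\big)^{3/2}}.
\]
On the support of the amplitude this is monotonic in $y$, and its absolute value is at least $(Rt)^{-2}|n_3-n_1||n_4-n_1|$. By the first derivative test in the variable $\log y$, the integral over $y$ is
\[
\ll\frac{R^6t}{|n_3-n_1||n_4-n_1|}.
\]
The denominator is unchanged if we swap $n_1$ and $n_2$, swap $n_3$ and $n_4$, or swap the two pairs. By the inequality of arithmetic and geometric means and \eqref{eq:fourth}, these terms contribute
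\[
\prec R^6t\sum_{t/(2\pi R^5)\le n\le Rt}\frac{|a(n)|^4}{n^2}\prec R^{11}.\qedhere
\]
\end{proof}

\section{Estimating via the large sieve}\label{sec:sieve}

For $\cU\in\{\cP,\cQ\}$ and $j\in\{1,2\}$, we define
\[
A_j^{\cU}:=\frac1{|\cU|}\sum_{p\in\cU}T_{p^j}.
\]
We let these operators act on $X$, and also on $Y_q$ if $\cU=\cP$. This section treats the three cases together. We write $U=L$ or $U=Q$ accordingly, so that $\cU\subset(U,2U]$ and $|\cU|\ge8U/\ell$.

\subsection{The exceptional spectrum}
A cuspidal basis vector with $|t|\le k^{20}$ is called \emph{exceptional} if its eigenvalue under $A_1^\cU$ or $A_2^\cU$ exceeds $1/\ell$ in absolute value. A real number $t$ with $|t|\le k^{20}$ is called \emph{exceptional} if, for some $\chi$, the eigenvalue of $A_1^\cU$ or $A_2^\cU-1$ on $E_{\chi,\chi}(z,\frac12+it)$ exceeds $1/\ell$ in absolute value.

We use the large sieve of Thorner and Zaman \cite[Theorem 1.1]{TZ}, together with the bound for the size of the family recalled after that theorem. For $d\in\{2,3\}$, $D\ge1$ and $Z\ge D^{19}$, it gives
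\begin{equation}\label{eq:TZ}
\sum_\pi\Big|\sum_{\substack{n\le Z\\(n,N_\pi)=1}}c(n)\lambda_\pi(n)\Big|^2\ll_\eps Z^{1+\eps}\sum_{n\le Z}|c(n)|^2
\end{equation}
for any complex numbers $c(n)$. Here $\pi$ runs over the cuspidal automorphic representations of $\mathrm{GL}_d$ over $\mathbb Q$ with trivial central character and analytic conductor at most $D$, and $N_\pi$ is the arithmetic conductor.

\begin{lemma}\label{lem:few}
The number of exceptional basis vectors is $\prec R^{1/2}$. So is the Lebesgue measure of the set of exceptional $t$.
\end{lemma}

\begin{proof}
Let $\nu$ be the least integer with $Z:=(2U)^\nu\ge k^{800}$. Then $\nu\le\ell$ and $Z\prec k^{800}$. Suppose that $(x_p)_{p\in\cU}$ are complex numbers with $|x_p|\le U^{1/4}$, and that their sum $s$ satisfies $|s|\ge|\cU|/(2\ell)$. On the circle $|\zeta|=\nu/|s|\le\ell^3/U$, we have
\[
\prod_{p\in\cU}(1+x_p\zeta)=e^{s\zeta}\big(1+O(U^{-1/3})\big).
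\]
By Cauchy's formula and Stirling's formula, the $\nu$th elementary symmetric function of the $x_p$ therefore satisfies
\begin{equation}\label{eq:symm}
|e_\nu|=\frac{|s|^\nu}{\nu!}\big(1+O(\nu^{1/2}U^{-1/3})\big)\ge\frac1{2\,\nu!}\Big(\frac{|\cU|}{2\ell}\Big)^\nu.
\end{equation}

An exceptional basis vector comes from a newform $\varphi^*$ for which this applies to $x_p=\lambda_{\varphi^*}(p^j)$, with $j=1$ or $j=2$. The condition $|x_p|\le U^{1/4}$ holds by the Kim--Sarnak bound. Let $\pi$ be the representation generated by $\varphi^*$. Then $e_\nu$ is the sum of $\lambda_{\sym^j\pi}(n)$ over the products $n$ of $\nu$ distinct primes in $\cU$. There are at most $|\cU|^\nu/\nu!$ such $n$, and they are at most $Z$.

The only non-trivial quadratic character unramified at all primes other than $q$ is the Legendre symbol modulo $q$. It is odd, so twisting by it changes the parity of $\varphi^*$. Hence $\pi$ has no self-twist, and $\sym^2\pi$ is cuspidal \cite{GJ}. By \cite[Theorem 4.1.2]{Ram}, $\sym^2\pi$ determines $\pi$ up to twist, so it arises from at most two of our newforms. The analytic conductors of $\pi$ and $\sym^2\pi$ are at most $k^{41}$. Comparing \eqref{eq:TZ} with \eqref{eq:symm}, we find that the number of exceptional vectors is
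\[
\prec\nu!\,\Big(\frac{8\ell^2U}{|\cU|}\Big)^\nu\le\ell^{4\nu}\le Z^{4/m}\prec R^{1/2}.
\]

If $t$ is exceptional, then by \eqref{eq:eis} the bound \eqref{eq:symm} applies to $x_p=\chi(p)^jp^{-ijt}$ for one of $\prec1$ pairs $(\chi,j)$. We argue in the same way, with the mean value theorem for Dirichlet polynomials \cite[Theorem 9.1]{IK} in place of \eqref{eq:TZ}.
\end{proof}

\subsection{Sparse functions}
We call a function on $X$ or $Y_q$ \emph{sparse} if it is $k^{10}$-Lipschitz, and its support has measure at most $R^{-30}$ and lies in $\{\hgt\le R^{1/2}\}$.

\begin{proposition}\label{prop:sparse}
Let $u$ be sparse, and let $1\le n\le\ell^{2/3}$ be an integer. Then
\begin{align}
\norm{A_1^\cU u}&\ll\ell^{-1}\norm{u}+k^{-9},\label{eq:A1}\\
\norm{(A_2^\cU)^nu-Pu}&\ll n\ell^{-1}\norm{u}+k^{-9}.\label{eq:A2}
\end{align}
If $u$ is also cuspidal, then
\begin{equation}\label{eq:A2cusp}
\norm{(A_2^\cU)^nu}\ll\ell^{-n}\norm{u}+k^{-9}.
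\end{equation}
\end{proposition}

\begin{proof}
View $u$ as a function on $\Gamma_0(N)\backslash\HH$, which changes heights by a factor at most $q$. The cosets in $\Gamma_0(N)\backslash\SL_2(\Z)$ have representatives whose bottom entries are at most $N$ in absolute value. Applying these to the standard fundamental domain and translating by integers, we see that the support of $u$ lifts to a set $E$ as in Lemma \ref{lem:single}. By the Cauchy--Schwarz inequality,
\[
|\langle u,\varphi\rangle|^2\prec R^{-1}\norm{u}^2
\]
for every $\varphi$ as in \eqref{eq:fourier}.

Write $u=u'+u''$, where $u''$ consists of the constant component, the exceptional part of the spectral expansion, and the part with $|t|>k^{20}$. The first has norm at most $R^{-15}\norm{u}$. The second has norm $\prec R^{-1/4}\norm{u}$, by Lemma \ref{lem:few} and Parseval's identity. The third has norm at most $k^{-20}\norm{\nabla u}\le k^{-10}$. Thus
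\[
\norm{u''}\ll R^{-1/5}\norm{u}+k^{-10}.
\]
The operators $A_j^\cU$ have norm at most $3U$, and $(3U\ell)^n\prec1$. The contribution of $u''$ to each of the three estimates is therefore acceptable.

On the rest of the spectrum, both $A_1^\cU$ and $A_2^\cU-P$ have norm at most $1/\ell$. Since $P$ commutes with the Hecke operators and $(1+1/\ell)^n-1\ll n/\ell$, the three estimates hold for $u'$.
\end{proof}

From now on we write $A_j:=A_j^\cP$ and $B_j:=A_j^\cQ=\avg T_{q^j}$.

\section{Dyadic decomposition}\label{sec:dyadic}

Let $M(V):=\int_{F>V}F^2\,d\mu$. We reduce Theorem \ref{thm:upper} to the following comparison, which gains a power of $\ell$ when the level is raised by a power of $\ell$.

\begin{proposition}\label{prop:main}
Let $V\ge Q^3R^{16}$, and let $E$ be the set of $z\in X$ with $V<F(z)\le2V$ and $\hgt(z)\le R^{1/4}$. Then
\[
\int_EF^2\,d\mu\ll\ell^{-1/4}\big(M(V/Q^3)+k^{-1}\big).
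\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Put $\vartheta:=1/(240m)$, so that $Q^{3\vartheta}=\ell^{1/8}$ and $k^\vartheta\le R^{1/5}$. Let
\[
\Lambda:=\sup_{V\ge R^{16}}(V/R^{16})^\vartheta M(V).
\]
This is finite because $M(V)=0$ for $V\ge k$. The range $V\le Q^3R^{16}$ contributes at most $\ell^{1/8}$ to the supremum. For $Q^3R^{16}\le V\le k$, we apply Proposition \ref{prop:main} at the levels $2^iV\le k$ and use \eqref{eq:cusp}. This gives
\[
M(V)\ll R^{-1/5}+\ell^{-1/4}\sum_{i\ge0}M(2^iV/Q^3)\ll\big(1+\ell^{-1/8}\Lambda\big)(V/R^{16})^{-\vartheta}.
\]
Hence $\Lambda\ll\ell^{1/8}+\ell^{-1/8}\Lambda$, and so $\Lambda\ll\ell^{1/8}$. Since $R^{16}=k^{24576000\,\vartheta}$ and $M(V)\le1$, we conclude that
\[
M(V)\ll k^{2.5\cdot10^7\vartheta^2}V^{-\vartheta}\qquad(V\ge1).
\]

It follows that, for every $\theta>0$,
\[
M(V)\ll_\theta k^{10^8\theta^2}V^{-\theta}\qquad(V\ge1).
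\]
Indeed, if $\theta<10^{-8}$ we take $m=\lfloor1/(240\theta)\rfloor$, so that $\theta\le\vartheta\le2\theta$. Otherwise the bound follows from $F\le k$. With $\theta=2(r-2)$, we obtain
\[
\norm{F}_r^r\le1+(r-2)\int_1^\infty M(V)V^{r-3}\,dV\ll_r k^{4\cdot10^8(r-2)^2}.\qedhere
\]
\end{proof}

\section{The strategy for proving Proposition \ref{prop:main}}\label{sec:strategy}

By \eqref{eq:sub} and Proposition \ref{prop:sparse}, the large values of $F$ are majorised by a sparse function $w\ge0$ that lies almost entirely in the continuous spectrum. By \eqref{eq:partner}, if $F$ is large at one $q$-neighbour of $z$, then the other neighbours typically have to compensate. We will see that, for most such $z$, a small number of neighbours do so. The set $E$ then produces many pairs $(z_i,z_j)$ on which $w$ is large, although $w$ is large at few neighbours of $z$ altogether.

Configurations of this kind do occur in Ramanujan graphs, where they support localised eigenfunctions \cite{KK}. The next lemma shows that they are rare for a non-negative function in the continuous spectrum. The idea is that $A_2^nw$ stays close to $w$ for a long time. If the pairs in question were common, then a long Hecke path on $Y_q$ would often meet them twice, and Lemma \ref{lem:cuspidal} rules this out.

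Given $w\ge0$ on $X$ and $V\ge1$, we define
\begin{equation}\label{eq:cutoffs}
\alpha:=\min\Big\{1,\frac{L^2w}V\Big\},\qquad d_q(z):=\sum_{i=0}^q\alpha(z_i),\qquad\beta_q:=\min\Big\{1,\Big(2-\frac{d_q}{L^3}\Big)_+\Big\}.
\end{equation}
Here and below, the $z_i$ are the $q$-neighbours of $z$, and $x_+=\max\{x,0\}$. On $Y_q$ we use the weight $\omega_q:=\alpha^+\alpha^-\beta_q$.

\begin{lemma}\label{lem:paths}
Let $w:X\to[0,k]$ be $k^4$-Lipschitz, and suppose that its support has measure at most $R^{-31}$ and lies in $\{\hgt\le R^{2/5}\}$. Suppose that $M\ge k^{-1}$ satisfies
\[
\norm{w}\ll M^{1/2},\qquad\norm{w-Pw}\ll\ell^{-1}M^{1/2}.
\]
Then $\avg\cE_q(w,w;\omega_q)\ll\ell^{-1/4}M$.
\end{lemma}

\begin{proof}
Put $J:=\lfloor\ell^{1/2}\rfloor$, $S:=A_2^{21m}$ and $w_a:=S^aw$ for $1\le a\le J+1$. We will apply Proposition \ref{prop:sparse} to $w$, to the $w_a$, and to the images of $\omega_qw_a^-$ under $\Pi$ and $\Tr$. All of these are sparse. Indeed, $O(J)$ applications of Hecke operators, pullbacks, $\Pi$ and $\Tr$ cost a factor $\ell^{O(J)}\prec1$ in the supremum, the Lipschitz constant, and the measure and height of the support. The weight $\omega_q$ has Lipschitz constant $\prec k^4$. Since $M\ge k^{-1}$, the terms $k^{-9}$ in the proposition are negligible. By \eqref{eq:A2}, we have
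\begin{equation}\label{eq:wa}
\norm{w_a-w}\ll\ell^{-1/2}M^{1/2},\qquad\norm{w_a}+\norm{B_2w_a}+\norm{B_2w}\ll M^{1/2}.
\end{equation}

\medskip\noindent
\textbf{Step 1: A measure on paths.}
Fix $q$. On $Y_q$, the operator $S$ is given by a finite sum $Su(z)=\sum_\gamma c_\gamma u(\gamma z)$ with $c_\gamma>0$. For $z$ in a fundamental domain for $Y_q$ and a tuple $(\gamma_1,\dots,\gamma_{J+1})$, put $z^{(a)}:=\gamma_a\cdots\gamma_1z$. We give the space of such paths the positive measure
\[
d\sigma:=(q+1)\,c_{\gamma_1}\cdots c_{\gamma_{J+1}}\,w^+(z)\,w^-(z^{(J+1)})\,d\mu(z).
\]
Recall that $S$ is self-adjoint and commutes with the pullbacks. The total mass of $\sigma$ is therefore $Z_q:=\cE_q(w,w_{J+1};1)$. By \eqref{eq:ET} and \eqref{eq:wa},
\begin{equation}\label{eq:Z}
\avg Z_q\le\langle B_2w,w_{J+1}\rangle\ll M.
\end{equation}
In the same way, for $1\le a\le J$,
\begin{equation}\label{eq:first}
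\int\omega_q(z^{(a)})\,d\sigma=\cE_q(w_a,w_{J+1-a};\omega_q),
\end{equation}
and for $1\le a<b\le J$,
\begin{equation}\label{eq:second}
\int\omega_q(z^{(a)})\,\omega_q(z^{(b)})\,d\sigma=(q+1)\langle v,S^{b-a}u\rangle,
\end{equation}
where $v:=\omega_qw_a^+$ and $u:=\omega_qw_{J+1-b}^-$.

\medskip\noindent
\textbf{Step 2: Two visits are rare.}
Since $S$ preserves non-negativity, Lemma \ref{lem:cuspidal} shows that \eqref{eq:second} is at most
\[
(q+1)\langle v,S^{b-a}\Pi u\rangle+\frac2{q^2}\langle\Tr v,S^{b-a}\Tr u\rangle,
\]
where the second inner product is taken on $X$. By \eqref{eq:A2cusp} and $\ell^{21m}=L^{21}$, the first term is $\ll q^2L^{-21}M\ll M/L$.

For the second term, note that $d_q\le2L^3$ on the support of $\beta_q$. As $\alpha\le1$, the Cauchy--Schwarz inequality gives
\[
\Tr v(z)=\beta_q(z)\sum_{i\ne j}\alpha(z_i)\alpha(z_j)w_a(z_i)\le(2L^3)^{3/2}\Big(\sum_iw_a(z_i)^2\Big)^{1/2}.
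\]
Hence $\norm{\Tr v}^2\ll qL^9M$, and the same holds for $\Tr u$. By \eqref{eq:A2}, it also holds for $S^{b-a}\Tr u$. The second term is therefore $\ll L^9M/q\ll M/L$. We conclude that \eqref{eq:second} is $O(M/L)$.

\medskip\noindent
\textbf{Step 3: The second moment.}
Let $\Omega:=J^{-1}\sum_{a=1}^J\omega_q(z^{(a)})$. By Step 2 and $\omega_q\le1$, we have $\int\Omega^2\,d\sigma\ll Z_q/J+M/L$. Since $L\ge J$, it follows that
\[
\int\Omega\,d\sigma\le\Big(Z_q\int\Omega^2\,d\sigma\Big)^{1/2}\ll J^{-1/2}(Z_q+M).
\]
Averaging over $q$ and using \eqref{eq:Z} and \eqref{eq:first}, we obtain
\[
\frac1J\sum_{a=1}^J\avg\cE_q(w_a,w_{J+1-a};\omega_q)\ll\ell^{-1/4}M.
\]
Finally, \eqref{eq:ET} and \eqref{eq:wa} give
\begin{align*}
\avg\big|\cE_q(w,w;\omega_q)-\cE_q(w_a,w_b;\omega_q)\big|&\le\langle|w-w_a|,B_2w\rangle+\langle B_2w_a,|w-w_b|\rangle\\
&\ll\ell^{-1/2}M
\end{align*}
for $1\le a,b\le J$, and the lemma follows.
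\end{proof}

\section{The proof of Proposition \ref{prop:main}}\label{sec:proof}

Let $V$ and $E$ be as in the proposition, and put
\[
V_0:=V/Q^3,\qquad M:=M(V_0)+k^{-1},\qquad h:=F\mathbf 1_E.
\]
We have $\norm{h}^2\le M$, and we must show that $\norm{h}^2\ll\ell^{-1/4}M$.

\subsection{The majorant}
Let $\rho:X\to[0,1]$ be a $1$-Lipschitz function that equals $1$ for $\hgt\le R^{1/3}$ and vanishes for $\hgt\ge eR^{1/3}$. We define
\[
u_0:=\rho\cdot(F-V_0)_+,\qquad w:=A_2u_0+2A_1u_0.
\]
Then $\norm{u_0}^2\le M$, and the support of $u_0$ has measure at most $V_0^{-2}\le R^{-32}$. Hence $u_0$ is sparse, and $w$ satisfies the conditions on size, regularity and support in Lemma \ref{lem:paths}. By \eqref{eq:A1} and \eqref{eq:A2}, we have $\norm{w-Pu_0}\ll\ell^{-1}M^{1/2}$. This gives the remaining two hypotheses of the lemma, because $\norm{w-Pw}\le\norm{w-Pu_0}$.

We have $F\le u_0+V_0$ on $\{\hgt\le R^{1/3}\}$, and $A_21+2A_11\le3L$. Averaging \eqref{eq:sub} over $p\in\cP$ therefore gives
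\begin{equation}\label{eq:major}
F(z)\le w(z)+V/Q^2\qquad\text{if }\hgt(z)\le R^{1/3}/(4L^2).
\end{equation}
We define $\alpha$, $d_q$, $\beta_q$ and $\omega_q$ from $w$ and $V$ as in \eqref{eq:cutoffs}. On $E$ we have $w\ge F/2\ge V/2$, and hence $\alpha=1$. Thus
\begin{equation}\label{eq:h}
h\le2\alpha w\le2w.
\end{equation}

\subsection{Counting pairs}
Suppose that a $q$-neighbour $z_i$ of $z$ lies in $E$. Then $z$ and all its $q$-neighbours have height at most $q^2R^{1/4}$, so \eqref{eq:major} applies to them. Inserting it into \eqref{eq:partner} produces an error of at most $(q+2\sqrt q)V/Q^2\le F(z_i)/2$. Hence, for all $z$ and $i$,
\[
h(z_i)^2\le2h(z_i)\sum_{j\ne i}w(z_j)+4\sqrt q\,h(z_i)w(z).
\]
We multiply by $\beta_q(z)/q$, sum over $i$ and integrate over $X$. Using \eqref{eq:Ebeta} and $\int_X\sum_ih(z_i)^2\,d\mu=(q+1)\norm{h}^2$, we obtain
\[
\norm{h}^2\le\frac1q\int_X(1-\beta_q(z))\sum_ih(z_i)^2\,d\mu(z)+2\cE_q(h,w;\beta_q)+4\langle h,T_qw\rangle.
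\]
Write $w=\alpha w+w'$, where $w':=(1-\alpha)w$. By \eqref{eq:h} and \eqref{eq:ET},
\[
\cE_q(h,w;\beta_q)\le2\cE_q(w,w;\omega_q)+\langle h,T_{q^2}w'\rangle.
\]
Averaging over $q$ gives
\begin{multline}\label{eq:four}
\norm{h}^2\le\avg\frac1q\int_X(1-\beta_q(z))\sum_ih(z_i)^2\,d\mu(z)+2\langle h,B_2w'\rangle\\
+4\langle h,B_1w\rangle+4\,\avg\cE_q(w,w;\omega_q).
\end{multline}

\subsection{The four terms}
The first term in \eqref{eq:four} comes from points with many large neighbours. We have
\[
1-\beta_q(z)\le\frac{d_q(z)}{L^3}\le\frac1{LV}\sum_iw(z_i),\qquad\sum_ih(z_i)^2\le4V\sum_iw(z_i).
\]
By \eqref{eq:A2}, this term is therefore at most
\[
\frac4L\,\avg\norm{T_qw}^2=\frac4L\big(\norm{w}^2+\langle B_2w,w\rangle\big)\ll\frac ML.
\]

For the second term we compare the two ranges of primes. The function $w'$ is sparse, and $0\le w'\le\min\{w,V/L^2\}$. By \eqref{eq:A2}, both $A_2w'$ and $B_2w'$ lie within $O(\ell^{-1}M^{1/2})$ of $Pw'$. Moreover, $A_2w'\le3L\cdot V/L^2$ everywhere, while $h>V$ on $E$. Hence
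\[
\langle h,B_2w'\rangle=\langle h,A_2w'\rangle+O(M/\ell)\le\frac3L\norm{h}^2+O(M/\ell)\ll\frac M\ell.
\]

The third term is $O(M/\ell)$ by \eqref{eq:A1}, and the fourth is $O(\ell^{-1/4}M)$ by Lemma \ref{lem:paths}. We conclude that $\norm{h}^2\ll\ell^{-1/4}M$. This proves Proposition \ref{prop:main}, and with it Theorems \ref{thm:lower} and \ref{thm:upper}. \qed

\begin{thebibliography}{BKY13}

\bibitem[Bal67]{Balogh} C.~B. Balogh, \emph{Asymptotic expansions of the modified Bessel function of the third kind of imaginary order}, SIAM J. Appl. Math. \textbf{15} (1967), 1315--1323.

\bibitem[BKY13]{BKY} V.~Blomer, R.~Khan and M.~P. Young, \emph{Distribution of mass of holomorphic cusp forms}, Duke Math. J. \textbf{162} (2013), 2609--2644.

\bibitem[BM15]{BM} V.~Blomer and D.~Mili\'cevi\'c, \emph{The second moment of twisted modular $L$-functions}, Geom. Funct. Anal. \textbf{25} (2015), 453--516.

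\bibitem[BL03]{BL} J.~Bourgain and E.~Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. \textbf{233} (2003), 153--171.

\bibitem[DK00]{DK} W.~Duke and E.~Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. \textbf{139} (2000), 1--39.

\bibitem[GJ78]{GJ} S.~Gelbart and H.~Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978), 471--542.

\bibitem[GRS13]{GRS} A.~Ghosh, A.~Reznikov and P.~Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. \textbf{23} (2013), 1515--1568.

\bibitem[HH26]{HH} X.~Han and B.~Huang, \emph{$L^p$-norms of holomorphic cusp forms}, preprint (2026), arXiv:2611.22226.

\bibitem[HL94]{HL} J.~Hoffstein and P.~Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, with an appendix by D.~Goldfeld, J.~Hoffstein and D.~Lieman, Ann. of Math. \textbf{140} (1994), 161--181.

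\bibitem[HS10]{HS} R.~Holowinsky and K.~Soundararajan, \emph{Mass equidistribution for Hecke eigenforms}, Ann. of Math. \textbf{172} (2010), 1517--1528.

\bibitem[Iwa02]{Iw} H.~Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.

\bibitem[IK04]{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[IS95]{IS} H.~Iwaniec and P.~Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. \textbf{141} (1995), 301--320.

\bibitem[KK21]{KK} A.~Kamber and T.~Kaufman, \emph{Combinatorics via closed orbits: number theoretic Ramanujan graphs are not unique neighbor expanders}, arXiv:2103.04311 (2021).

\bibitem[Kha14]{Khan} R.~Khan, \emph{On the fourth moment of holomorphic Hecke cusp forms}, Ramanujan J. \textbf{34} (2014), 83--107.

\bibitem[Ki26]{Ki} H.~Ki, \emph{$L^4$-norms and sign changes of Maass forms}, Ann. of Math. \textbf{204} (2026), 741--775.

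\bibitem[Kim03]{Kim} H.~H. Kim, \emph{Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$}, with appendices by D.~Ramakrishnan and by H.~H. Kim and P.~Sarnak, J. Amer. Math. Soc. \textbf{16} (2003), 139--183.

\bibitem[LMR18]{LMR} S.~Lester, K.~Matom\"aki and M.~Radziwi{\l}{\l}, \emph{Small scale distribution of zeros and mass of modular forms}, J. Eur. Math. Soc. \textbf{20} (2018), 1595--1627.

\bibitem[Li10]{Li} X.~Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010), 727--755.

\bibitem[Ram00]{Ram} D.~Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. \textbf{152} (2000), 45--111.

\bibitem[RS94]{RS} Z.~Rudnick and P.~Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. \textbf{161} (1994), 195--213.

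\bibitem[TZ21]{TZ} J.~Thorner and A.~Zaman, \emph{An unconditional $\mathrm{GL}_n$ large sieve}, Adv. Math. \textbf{378} (2021), 107529.

\bibitem[Xia07]{Xia} H.~Xia, \emph{On $L^\infty$ norms of holomorphic cusp forms}, J. Number Theory \textbf{124} (2007), 325--327.

\bibitem[You19]{Young} M.~P. Young, \emph{Explicit calculations with Eisenstein series}, J. Number Theory \textbf{199} (2019), 1--48.

\bibitem[Zen23]{Zenz} P.~Zenz, \emph{Sharp bound for the fourth moment of holomorphic Hecke cusp forms}, Int. Math. Res. Not. (2023).

\end{thebibliography}

\end{document}
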